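\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\K}{\mathcal K}
\renewcommand{\L}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\tM}{\widetilde{\mathcal M}}
\newcommand{\N}{\mathcal N}
\renewcommand{\P}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\W}{\mathcal W}
\newcommand{\Y}{\mathcal Y}
\newcommand{\sG}{\mathscr G}
\newcommand{\sU}{\mathscr U}
\newcommand{\sX}{\mathscr X}
\newcommand{\oo}{\mathbin{\bar\otimes}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\PC}{PC}

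\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{A characterization of W$^*$-superrigidity for graph products\\ of wreath-like product groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We determine the finite graphs over which all graph products of the property (T) wreath-like product groups considered in \cite{CDD23} are W$^*$-superrigid. They are exactly the graphs in which no two non-adjacent vertices are separated by their common neighbours. For such a graph product $\Ga$ and an \emph{arbitrary} group $\La$, every $\ast$-isomorphism $\L(\Ga)\to\L(\La)$ is composed of a group isomorphism, a character and finitely many partial conjugations by unitaries. The condition holds for almost all graphs. It also holds for all flower-shaped graphs with at least five petals, for which Chifan, Davis and Drimbe recognized $\Ga$ among graph products, assuming that the cliques have distinct sizes. A C$^*$-superrigidity theorem follows as well.
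\end{abstract}

\section{Introduction}

The left regular representation of a countable group $\Ga$ generates a von Neumann algebra $\L(\Ga)$ \cite{MvN43}, and much of the group can be lost in the passage. By Connes' theorem \cite{Co76}, for instance, all icc amenable groups give the same factor. At the other extreme, $\Ga$ is called \emph{W$^*$-superrigid} if every group $\La$ with $\L(\La)\cong\L(\Ga)$ is isomorphic to $\Ga$. Ioana, Popa and Vaes \cite{IPV10} found the first such groups by means of Popa's deformation/rigidity theory \cite{Po06}. Later examples include left-right wreath products \cite{BV12}, amalgamated free products \cite{CI17} and property (T) wreath-like products \cite{CIOS21}.

Graph products of groups were defined by Green \cite{Gr90}, and their operator algebras were studied by Caspers and Fima \cite{CF14}. There are now several theorems which recover the graph and the vertex algebras from an isomorphism between \emph{two graph products}, see \cite{CDD22,BCC24,DV25,HI25}. The work closest to ours is that of Chifan, Davis and Drimbe \cite{CDD23}. They consider graph products $\Ga$ of property (T) wreath-like product groups over a cycle of cliques of pairwise distinct sizes. They find the clique subgroups of $\Ga$ inside any group $\La$ with $\L(\La)\cong\L(\Ga)$, and their main theorem \cite[Theorem C]{CDD23} states that $\La\cong\Ga$, provided that $\La$ is itself a non-trivial graph product of infinite groups. Whether these groups are W$^*$-superrigid is left open in \cite[Remark 7.2]{CDD23}.

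We answer this question, and the corresponding question for every finite graph. Our main result, Theorem \ref{C}, makes no assumption on $\La$ or on the sizes of the cliques, and it replaces cycles of cliques by a condition on the graph which is both necessary and sufficient.

\subsection{Statements of the main results}

All graphs are finite, simple and non-empty. Given a graph $\sG$ with vertex set $V$ and groups $(\Ga_a)_{a\in V}$, the \emph{graph product} $\Ga=\sG\{\Ga_a\}$ is obtained from $\ast_{a\in V}\Ga_a$ by making $\Ga_a$ and $\Ga_b$ commute whenever $a$ and $b$ are adjacent. For $S\subset V$ we put $\Ga_S=\langle\Ga_a: a\in S\rangle$. We write $\lk(a)$ for the set of neighbours of $a$, and $\st(a)=\lk(a)\cup\{a\}$. As in \cite{CDD23}, a \emph{clique} is a \emph{maximal} set of pairwise adjacent vertices.

The relevant condition on $\sG$ comes from the theory of perfect graphs \cite{HHM89}.

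\begin{defn}
Two distinct non-adjacent vertices $a,b$ form a \emph{two-pair} if every path from $a$ to $b$ meets $\lk(a)\cap\lk(b)$. In particular, vertices in different connected components form a two-pair.
\end{defn}

\begin{ex}
The following graphs have no two-pair.
\begin{enumerate}
\item The cycles of $n\geq5$ cliques from the class ${\rm CC}_1$ of \cite{CDD22,CDD23}, see Proposition \ref{flowers}.
\item Connected graphs of girth at least $5$ without cut vertices, since two vertices then have at most one common neighbour.
\item Complete graphs, and joins of graphs without two-pairs.
\item Almost all graphs. In a uniformly random graph on $n$ vertices, fix $a,b$ and $\lfloor n/2\rfloor-1$ disjoint pairs $(c,d)$ of other vertices. Independently and with probability $2^{-5}$, each pair gives a path $a,c,d,b$ with $c\notin\lk(b)$ and $d\notin\lk(a)$. So a two-pair exists with probability at most $n^2(31/32)^{\lfloor n/2\rfloor-1}$.
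\end{enumerate}
A graph without two-pairs may have separating stars, and distinct vertices with $\st(a)\subset\st(b)$.
\end{ex}

Our vertex groups are those of \cite[Corollary B]{CDD23}. Let $\W$ be the class of property (T) groups in $\mathcal{WR}(A,B\curvearrowright I)$, where $A\neq1$ is abelian, $B\neq 1$ is an icc subgroup of a hyperbolic group, the action $B\curvearrowright I$ has amenable stabilizers, and every non-trivial element of $B$ moves infinitely many points of $I$; see Section \ref{sec.wr}. The canonical unitaries of $\L(\Ga)$ and $\L(\La)$ are denoted by $u_g$ and $v_\lambda$, and $\mathbb T\La=\{cv_\lambda: c\in\mathbb T,\lambda\in\La\}$.

The first step is to recover the clique subgroups. This can be done for every graph, which extends \cite[Theorem 7.1(1)]{CDD23}.

\begin{main}\label{A}
Let $\sG$ be any graph and let $\Ga=\sG\{\Ga_a\}$ with all $\Ga_a\in\W$. Let $\La$ be any group and $\Theta:\L(\Ga)\to\L(\La)$ a $\ast$-isomorphism. Then for every clique $C$ there is a unitary $w_C\in\L(\La)$ such that
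\begin{equation}\label{local}
w_C\Theta(u_g)w_C^*\in\mathbb T\La\quad\text{for all }g\in\Ga_C.
\end{equation}
\end{main}

The second step is to assemble these subgroups. The unitaries $w_C$ cannot in general be taken equal, because of the following automorphisms. Suppose that $V=V_1\cup V_2$ and that no edge joins $V_1\setminus V_2$ to $V_2\setminus V_1$, so that $\Ga=\Ga_{V_1}\ast_{\Ga_{V_1\cap V_2}}\Ga_{V_2}$. If a unitary $y\in\L(\Ga_{V_2})$ commutes with $\L(\Ga_{V_1\cap V_2})$, then $\id\ast\ad(y)$ is an automorphism of $\L(\Ga)$. We call it a \emph{partial conjugation}, after its group theoretic model (see \cite{GM19}), and we let $\PC(\L(\Ga))$ be the group generated by the partial conjugations. Taking $V_1=\emptyset$ shows that it contains the inner automorphisms. For a character $\eta:\Ga\to\mathbb T$ and an isomorphism $\delta:\Ga\to\La$, let $\Psi_{\eta,\delta}:\L(\Ga)\to\L(\La)$ be given by $u_g\mapsto\eta(g)v_{\delta(g)}$.

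\begin{main}\label{B}
Let $\sG$ be a graph without two-pairs and let $\Ga=\sG\{\Ga_a\}$ be a graph product of arbitrary icc groups. Let $\Theta:\L(\Ga)\to\L(\La)$ be a $\ast$-isomorphism such that for every clique $C$ some unitary $w_C$ satisfies \eqref{local}.

Then $\Theta=\Psi_{\eta,\delta}\circ\phi$ for a character $\eta$, a group isomorphism $\delta:\Ga\to\La$ and some $\phi\in\PC(\L(\Ga))$.
\end{main}

Combining these theorems with a construction in the opposite direction gives the main result.

\begin{main}\label{C}
For a graph $\sG$ the following are equivalent.
\begin{enumerate}
\item $\sG$ has no two-pair.
\item Every graph product $\Ga=\sG\{\Ga_a\}$ with vertex groups in $\W$ is W$^*$-superrigid.
\item For every such $\Ga$ and every group $\La$, each $\ast$-isomorphism $\L(\Ga)\to\L(\La)$ has the form $\Psi_{\eta,\delta}\circ\phi$ with $\phi\in\PC(\L(\Ga))$.
\end{enumerate}
\end{main}

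To prove that 1.\ is necessary we use vertex groups containing an involution. Failure for \emph{every} choice of vertex groups follows from the isomorphism of the free group factors, which is the main result of the recent preprint \cite{OAI26}. We keep it as an explicit hypothesis. Theorems \ref{A}--\ref{C} and Corollary \ref{E} do not depend on it.

\begin{main}\label{D}
Assume that $\L(\mathbb F_2)\cong\L(\mathbb F_3)$. Let $\sG$ have a two-pair and let $\Ga=\sG\{\Ga_a\}$ be a graph product of icc property (T) groups. Then there are continuum many pairwise non-isomorphic non-trivial graph products $\La$ of infinite groups with $\L(\La)\cong\L(\Ga)$.
\end{main}

Granting \cite{OAI26}, each individual graph product of groups in $\W$ is therefore W$^*$-superrigid if and only if its graph has no two-pair. A cycle of \emph{four} cliques does have a two-pair, so this case must then be excluded from \cite[Theorem C]{CDD23}; see Remark \ref{four}.

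In the C$^*$-algebraic setting we need neither torsion freeness nor any hypothesis on $\La$, in contrast with \cite[Corollary D]{CDD23}.

\begin{mcor}\label{E}
Let $\sG$ be a graph without two-pairs such that $\st(a)\neq V$ for all $a\in V$, and let $\Ga=\sG\{\Ga_a\}$ with all $\Ga_a\in\W$. Then every group $\La$ with $C^*_r(\La)\cong C^*_r(\Ga)$ is isomorphic to $\Ga$.
\end{mcor}

Like the earlier superrigidity theorems, Theorem \ref{A} starts from the comultiplication associated with $\La$ \cite{PV09,IPV10}. We use it to build a $\La$-equivariant conditional expectation on the basic constructions of the clique algebras. Its range turns out to be atomic, and the stabilizers of the atoms supply subgroups of $\La$. Ioana's ultrapower technique \cite{Io11} enters only to rule out a degenerate case, and the final passage to commensurators follows the strategy of \cite{CI17,CDD23}.

For Theorem \ref{B} we move the vertex groups into $\mathbb T\La$ one at a time. The key point is Lemma \ref{paths}. If a unitary of non-zero trace conjugates the next vertex group into $\mathbb T\La$, then it factors along \emph{every} path which joins that vertex to those already treated. When there is no two-pair, these factorizations force the conjugation to come from partial conjugations.

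\section{Preliminaries}

\subsection{Terminology}
Groups are countable, and icc groups are non-trivial. For a tracial von Neumann algebra $(\M,\tau)$ we write $\sU(\M)$ for the unitary group. For a von Neumann subalgebra $\Q$, we write $E_\Q$ for the trace preserving conditional expectation and $\langle\M,e_\Q\rangle$ for the basic construction. The latter is the commutant of the right action of $\Q$ on $L^2(\M)$, and it carries the trace $\Tr(xe_\Q y)=\tau(xy)$. The \emph{support} of $x=\sum\hat x(\lambda)v_\lambda\in\L(\La)$ is $\{\lambda:\hat x(\lambda)\neq0\}$. The support of a product is contained in the product of the supports.

\subsection{Popa's intertwining-by-bimodules techniques}

\begin{thm}[{\cite[Theorem 2.1, Corollary 2.3]{Po03}}]\label{popa}
Let $\P\subset p\M p$ and $\Q\subset\M$ be von Neumann subalgebras. The following are equivalent, and we write $\P\prec\Q$ when they hold.
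\begin{enumerate}
\item There are a normal, possibly non-unital, $\ast$-homomorphism $\varphi:\P\to M_k(\Q)$ and $0\neq X\in M_{1,k}(p\M)$ with $xX=X\varphi(x)$ for all $x\in\P$.
\item No sequence $u_n\in\sU(\P)$ satisfies $\|E_\Q(xu_ny)\|_2\to0$ for all $x,y\in\M$.
\item $pL^2(\M)$ contains a non-zero $\P$-$\Q$-subbimodule of finite right dimension.
\item Some non-zero positive element of $pL^1(\langle\M,e_\Q\rangle)p$ commutes with $\P$.
\end{enumerate}
\end{thm}

We use the following standard facts about unital subalgebras.
\begin{itemize}
\item[(I1)] If $\P\nprec\Q_i$ for $i=1,\dots,k$, then a single sequence as in 2.\ works for all $i$; see the proof of \cite[Theorem 4.3]{IPP05}.
\item[(I2)] If $\P\prec\Q$, then $\Q'\cap\M\prec\P'\cap\M$ \cite[Lemma 3.5]{Va08}.
\item[(I3)] If $\P\prec\Q$, $\Q\prec\Q_1$ and $\Q'\cap\M=\mathbb C1$, then $\P\prec\Q_1$ \cite[Lemma 3.7]{Va08}.
\end{itemize}
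When $\M=\L(\La)$ and $\Sigma,\Sigma'<\La$, we have two more.
\begin{itemize}
\item[(I4)] $\P\prec\L(\Sigma)$ if and only if there is a finite set $F\subset\La$ with $\inf_{u\in\sU(\P)}\sum_{\lambda\in F\Sigma F}|\hat u(\lambda)|^2>0$.
\item[(I5)] An $\L(\Sigma)$-$\L(\Sigma')$-subbimodule of $\ell^2(\La)$ of finite right dimension is supported on the set of $\lambda$ with $[\Sigma:\Sigma\cap\lambda\Sigma'\lambda^{-1}]<\infty$. Hence $\P\prec\L(\Sigma)$ and $\L(\Sigma)\prec\L(\Sigma')$ imply $\P\prec\L(\Sigma')$.
\end{itemize}
Fact (I4) restates condition 2. For (I5), let $f$ be the projection onto the bimodule. The function $\lambda\Sigma'\mapsto\Tr(fv_\lambda e_{\L(\Sigma')}v_\lambda^*)$ is summable and $\Sigma$-invariant, so it vanishes on infinite orbits. The last assertion then follows from (I4). Compare \cite[Lemma 2.2]{CI17}.

We also need Ioana's ultrapower technique, in the form given in \cite[Theorem 4.1]{DHI16} and \cite[Theorem 6.1]{CDD23}. The \emph{comultiplication} of $\M=\L(\La)$ is the trace preserving embedding $\Delta:\M\to\M\oo\M$ with $\Delta(v_\lambda)=v_\lambda\otimes v_\lambda$.

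\begin{thm}[\cite{Io11}]\label{ultra}
Let $\La$ be icc and let $\P,\Q\subset\M=\L(\La)$ satisfy $\Delta(\P)\prec\M\oo\Q$. Then there is a decreasing sequence of subgroups $\Sigma_k<\La$ such that $\P\prec\L(\Sigma_k)$ for all $k$ and $\Q'\cap\M\prec\L(\bigcup_kC_\La(\Sigma_k))$.
\end{thm}

\subsection{Graph product groups}
From now on $\Ga=\sG\{\Ga_a\}$ is a graph product of icc groups, and
\[\M=\L(\Ga),\qquad \M_S=\L(\Ga_S),\qquad \sU_S=\sU(\M_S)\qquad(S\subset V).\]
We identify $S$ with the subgraph it spans. We put $\lk(S)=\bigcap_{a\in S}\lk(a)$, and we let $\partial S$ be the set of vertices outside $S$ which have a neighbour in $S$. Killing the vertex groups outside $S$ defines a retraction $r_S:\Ga\to\Ga_S$ with $r_S(\Ga_T)=\Ga_{S\cap T}$. In particular $\M_S\cap\M_T=\M_{S\cap T}$.

\begin{lem}\label{groups}
Let $a\in V$, let $\Ga_a^0<\Ga_a$ have finite index, and let $C,D$ be cliques.
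\begin{enumerate}
\item The centralizer of $\Ga_a^0$ in $\Ga$ is $\Ga_{\lk(a)}$. Consequently, for every $S\subset V$ we have $\M_S'\cap\M=\M_{\lk(S)}$, and $\M_S$ is a factor. Also $\M_C'\cap\M=\mathbb C1$.
\item If $a\in S$ and $\gamma\Ga_a^0\gamma^{-1}\subset\Ga_S$, then $\gamma\in\Ga_S\Ga_{\lk(a)}$.
\item For $\gamma\in\Ga$ we have $\Ga_D\cap\gamma^{-1}\Ga_C\gamma=\Ga_R$ for some $R\subset C\cap D$. Moreover $R\neq D$, unless $C=D$ and $\gamma\in\Ga_C$.
\item If $\M_D\prec\M_C$, then $C=D$.
\end{enumerate}
\end{lem}

\begin{proof}
1. A non-trivial element of $\Ga_a$ is not conjugate into $\Ga_{\lk(a)}$, so it fixes only one vertex of the Bass--Serre tree of $\Ga_{V\setminus\{a\}}\ast_{\Ga_{\lk(a)}}\Ga_{\st(a)}$. Its centralizer thus lies in $\Ga_a\times\Ga_{\lk(a)}$, and the first assertion follows since $\Ga_a$ is icc. Hence every element outside $\Ga_{\lk(a)}$ has infinitely many $\Ga_a$-conjugates, which gives the other assertions.

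2. Applying $r_S$ shows that $r_S(\gamma)^{-1}\gamma$ centralizes $\Ga_a^0$.

3. By \cite[Proposition 3.4]{AM10}, the intersection equals $h\Ga_Rh^{-1}$ with $R\subset C\cap D$ and $h\in\Ga_D$, and $\Ga_R$ is normal in $\Ga_D$. If $R=D$, then $C=D$ and $\gamma\Ga_C\gamma^{-1}\subset\Ga_C$. In that case $r_C(\gamma)^{-1}\gamma$ centralizes $\Ga_C$, so it is trivial.

4. This follows from (I5) and part 3, since the vertex groups are infinite.
\end{proof}

The next statement is the case of a trivial action in \cite[Theorem 6.1]{CDD22}, which rests on \cite{IPP05}.

\begin{thm}[\cite{CDD22}]\label{rigid}
Let $\D$ be a tracial von Neumann algebra and let $\Q\subset q(\D\oo\M)q$ be a property (T) von Neumann subalgebra. Then $\Q\prec\D\oo\M_C$ for some clique $C$.
\end{thm}

\subsection{Wreath-like product groups}\label{sec.wr}
A group $G$ belongs to $\mathcal{WR}(A,B\curvearrowright I)$ if there is an epimorphism $\varepsilon:G\to B$ with kernel $\bigoplus_{i\in I}A_i$, where $A_i\cong A$ and $gA_ig^{-1}=A_{\varepsilon(g)i}$ for all $g\in G$ and $i\in I$ \cite{CIOS21}. The groups in $\W$ are icc \cite{CIOS21}. By \cite[Section 2.3]{CIOS21}, the class $\W$ contains groups with $A=\mathbb Z/2\mathbb Z$, hence groups containing involutions. Apart from these facts and property (T), we only use the following theorem about $\W$.

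\begin{thm}[{\cite[Corollary B]{CDD23}}]\label{products}
Let $G$ be a direct product of finitely many groups in $\W$. Let $H$ be any group, $t>0$, and $\theta:\L(G)^t\to\L(H)$ a $\ast$-isomorphism. Then $t=1$ and $\theta=\ad(u)\circ\Psi_{\eta,\delta}$ for a unitary $u$, a character $\eta$ and an isomorphism $\delta:G\to H$.
\end{thm}

\subsection{Factorization of unitaries}
The first lemma isolates a familiar maximality argument, used for example in \cite[Theorem 5.1]{IPP05}.

\begin{lem}\label{module}
Let $\Q$ be a unital subfactor of a tracial von Neumann algebra $\B$. Let $\Y\subset\B$ be a weakly closed right $\Q$-module with $\Y^*\Y\subset\Q$. Then $\Y=\Omega\Q$ for a partial isometry $\Omega\in\Y$.
\end{lem}

\begin{proof}
If $y\in\Y$, then $|y|\in\Q$, so the polar part $\lim_{\epsilon\to0}y(|y|+\epsilon)^{-1}$ of $y$ lies in $\Y$. Let $\Omega$ be a maximal partial isometry in $\Y$. For $y\in\Y$ put $y'=y-\Omega(\Omega^*y)\in\Y$. If $y'\neq0$, then $\Omega\Omega^*\neq1$, hence $\Omega^*\Omega\neq1$. As $\Q$ is a factor, $y'm(1-\Omega^*\Omega)\neq0$ for some $m\in\Q$. Adding the polar part of this element to $\Omega$ contradicts maximality. So $y=\Omega(\Omega^*y)\in\Omega\Q$.
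\end{proof}

Part 3 of the second lemma is a variant of the description of normalizers of tensor factors in \cite[Section 2.5]{CDD22}.

\begin{lem}\label{factor}
Let $x\in\sU(\M)$ and let $S,T\subset V$ be disjoint.
\begin{enumerate}
\item If $a\in S$ and $x\M_ax^*\subset\M_S$, then $x\in\sU_S\sU_{\lk(a)}$.
\item If no edge joins $S$ to $T$ and $x$ is supported on $\Ga_S\Ga_T$, then $x\in\sU_S\sU_T$.
\item If $T\subset\lk(S)$, $x\in\M_{S\cup T}$ and $x^*\M_Sx\subset\M_S$, then $x\in\sU_S\sU_T$.
\end{enumerate}
\end{lem}

\begin{proof}
1. Put $\alpha(g)=xu_gx^*\in\sU_S$ for $g\in\Ga_a$, and
\[\Y=\M_S\cap x\M_{\lk(a)}=\{y\in\M_S:\alpha(g)y=yu_g\text{ for all }g\in\Ga_a\}.\]
By Lemma \ref{module}, $\Y=\Omega\M_{S\cap\lk(a)}$ for a partial isometry $\Omega\in\Y$. It suffices to show that $\xi=(1-\Omega\Omega^*)x$ is zero.

We have $\alpha(g)\xi=\xi u_g$. So the norm of the component of $\xi$ on a coset $\Ga_S\gamma$ is invariant under right translation by $\Ga_a$. Thus $\xi$ is supported on cosets with finite $\Ga_a$-orbit, hence on $\Ga_S\Ga_{\lk(a)}$ by Lemma \ref{groups}(2). On the other hand, for $h\in\Ga_{\lk(a)}$ we have $E_{\M_S}(xu_h^*)\in\Y$, and so $E_{\M_S}(\xi u_h^*)=(1-\Omega\Omega^*)E_{\M_S}(xu_h^*)=0$. Therefore $\xi=0$.

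2. Write $x=\sum_{g\in\Ga_S}u_gy_g$ with $y_g=E_{\M_T}(u_g^*x)$. Let $g,h\in\Ga_S$ and $1\neq k\in\Ga_T$. By the normal form in $\Ga_S\ast\Ga_T$, the coefficient of $y_gy_h^*$ at $k$ equals the coefficient of $xx^*=1$ at $gkh^{-1}$, which is zero. So $y_gy_h^*\in\mathbb C1$ for all $g,h$. The $y_g$ are therefore scalar multiples of a single $y\in\sU_T$, and $xy^*\in\sU_S$.

3. Write $x=\sum_{g\in\Ga_T}u_gy_g$ with $y_g\in\M_S$. For $m\in\M_S$, comparing coefficients in $mx=x(x^*mx)$ gives $my_g=y_g(x^*mx)$. Thus $y_gy_h^*$ is central in the factor $\M_S$, and we conclude as in part 2.
\end{proof}

\section{Locating subalgebras inside clique algebras}

In this section $\D$ is $\mathbb C$ or a II$_1$ factor, $\tM=\D\oo\M$ and $\tM_S=\D\oo\M_S$. For $X\subset\Ga$, let $\Pi_X$ be the projection of $L^2(\tM)$ onto $L^2(\D)\otimes\ell^2(X)$. We adapt the control of intertwiners from \cite{Po03,IPP05} so as to treat all cliques at once.

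\begin{defn}
A set $R\subset V$ is \emph{small} if it is a proper subset of a clique. A bounded sequence $(x_n)$ in $\tM$ \emph{escapes} if $\|E_{\tM_R}(yx_nz)\|_2\to0$ for all $y,z\in\tM$ and all small $R$. A unital von Neumann subalgebra $\P\subset\tM$ is \emph{thick} if it contains an escaping sequence of unitaries.
\end{defn}

Equivalently, $(x_n)$ escapes if $\|\Pi_{\gamma\Ga_R\gamma'}(x_n)\|_2\to0$ for all $\gamma,\gamma'\in\Ga$ and all small $R$. By (I1), $\P$ is thick if and only if $\P\nprec\tM_R$ for all small $R$.

For a clique $C$, let $\Y_C(\P)$ be the set of $x\in\tM$ such that for every $\epsilon>0$ there is a finite set $F\subset\Ga$ with
\[\|ux-\Pi_{F\Ga_C}(ux)\|_2\leq\epsilon\quad\text{for all }u\in\sU(\P).\]
This is a $\P$-$\tM_C$-bimodule. It is $\|\cdot\|_2$-closed in $\tM$, hence weakly closed. Approximation by finitely supported elements gives the following criterion, for fixed $x_1,\dots,x_k\in\tM$:
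\begin{equation}\label{criterion}
\sU(\P)x\subset\Big\{\sum_{i=1}^kx_ic_i: c_i\in\tM_C,\ \|c_i\|\leq1\Big\}\quad\Longrightarrow\quad x\in\Y_C(\P).
\end{equation}

\begin{lem}\label{orth}
Let $\P\subset\tM$ be thick, let $C,D$ be cliques, and let $x\in\Y_C(\P)$ and $y\in\Y_D(\P)$. Then $x^*y=0$ if $C\neq D$, and $x^*y\in\tM_C$ if $C=D$.
\end{lem}

\begin{proof}
Fix $d\in\sU(\D)$ and $\gamma\in\Ga$, with $\gamma\notin\Ga_C$ in the case $C=D$. We show that $c=\langle x^*y,d\otimes u_\gamma\rangle$ vanishes. Let $u_n\in\sU(\P)$ escape, and note that $c=\langle u_ny,u_nx(d\otimes u_\gamma)\rangle$. Given $\epsilon>0$, choose a finite set $F$ which works for both $x$ and $y$. With $X=F\Ga_D\cap F\Ga_C\gamma$ we obtain
\[|c|\leq\|\Pi_X(u_ny)\|_2\,\|x\|_2+\epsilon(\|x\|_2+\|y\|_2).\]
The set $X$ is a finite union of left cosets of $\Ga_D\cap\gamma^{-1}\Ga_C\gamma$. By Lemma \ref{groups}(3), this group is $\Ga_R$ with $R$ small. So the first term tends to $0$ as $n\to\infty$, and $c=0$.
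\end{proof}

\begin{prop}\label{position}
Let $\P\subset\tM$ be thick. Assume that for every non-zero projection $q\in\P'\cap\tM$ there is a clique $D$ with $\P q\prec\tM_D$. Then there are partial isometries $\Omega_D\in\tM$, indexed by the cliques and possibly zero, such that
\[\Y_D(\P)=\Omega_D\tM_D,\qquad\Omega_D\Omega_D^*\in\P'\cap\tM,\qquad\sum_D\Omega_D\Omega_D^*=1,\qquad\Omega_D^*\P\Omega_D\subset\tM_D.\]
\end{prop}

\begin{proof}
Lemmas \ref{orth} and \ref{module} give $\Omega_D$ with $\Y_D(\P)=\Omega_D\tM_D$ and $\Omega_D^*\P\Omega_D\subset\tM_D$. The projection $\Omega_D\Omega_D^*$ is the left support of the left $\P$-module $\Y_D(\P)$, so it commutes with $\P$. These projections are mutually orthogonal by Lemma \ref{orth}. Put $q=1-\sum_D\Omega_D\Omega_D^*$. If $q\neq0$, then Theorem \ref{popa}(1) and \eqref{criterion} provide a clique $D$ and $0\neq x\in\Y_D(\P)$ with $qx=x$. This is impossible, since $q\Omega_D=0$.
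\end{proof}

\section{An equivariant expectation on the basic construction}\label{sec.exp}

In this section and the next, the vertex groups are icc with property (T), and $\M=\L(\Ga)=\L(\La)$ for some group $\La$. Then $\La$ is icc, because $\M$ is a factor. Let $\Delta$ be the comultiplication associated with $\La$.

\begin{lem}\label{thick}
For every clique $C$, the algebra $\Delta(\M_C)\subset\M\oo\M$ is thick.
\end{lem}

\begin{proof}
Suppose that $\Delta(\M_C)\prec\M\oo\M_R$ with $R$ small, and take $\Sigma_k$ as in Theorem \ref{ultra}. By (I2) we have $\L(C_\La(\Sigma_k))\prec\M_C'\cap\M=\mathbb C1$, so each $C_\La(\Sigma_k)$ is finite. Their increasing union is amenable. But $\lk(R)\neq\emptyset$, so $\M_R'\cap\M=\M_{\lk(R)}$ is a non-amenable factor. It cannot be intertwined into an amenable algebra, a contradiction.
\end{proof}

By Lemma \ref{thick} and Theorem \ref{rigid}, Proposition \ref{position} applies to $\Delta(\M_C)$. We obtain partial isometries $\Omega_{C,D}\in\M\oo\M$ and $\ast$-homomorphisms $\varphi_{C,D}:\M_C\to\M\oo\M_D$ such that
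\begin{equation}\label{omega}
\sum_D\Omega_{C,D}\Omega_{C,D}^*=1,\qquad\Delta(m)\Omega_{C,D}=\Omega_{C,D}\,\varphi_{C,D}(m)\quad(m\in\M_C).
\end{equation}
Consider the direct sums, taken over all cliques,
\[\HH=\bigoplus_DL^2(\M),\qquad\N=\bigoplus_D\langle\M,e_D\rangle\subset\mathbb B(\HH),\qquad\text{where }e_D=e_{\M_D}.\]
We embed $\M$ diagonally in $\N$, equip $\N$ with the sum $\Tr$ of the canonical traces, and write $b_D$ for the components of $b\in\N$. By \eqref{omega}, the formula
\[W_C(x)=(\Delta(x)\Omega_{C,D})_D\qquad(x\in\M)\]
defines an isometry $W_C:L^2(\M)\to\bigoplus_DL^2(\M\oo\M)=L^2(\M)\otimes\HH$.

\begin{prop}\label{Phi}
The formula $\Phi(b)_C=W_C^*(1\otimes b)W_C$ defines a normal unital completely positive map $\Phi:\N\to\N$ with the following properties.
\begin{enumerate}
\item $\Phi(v_\lambda bv_\lambda^*)=v_\lambda\Phi(b)v_\lambda^*$ for all $\lambda\in\La$ and $b\in\N$.
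\item $\Phi(m)=\tau(m)1$ for all $m\in\M$.
\item $\Phi\circ\Phi=\Phi$.
\end{enumerate}
\end{prop}

\begin{proof}
For $m\in\M_C$, the isometry $W_C$ intertwines right multiplication by $m$ with right multiplication by $(\varphi_{C,D}(m))_D$, and the latter commutes with $1\otimes\N$. Hence $\Phi(b)_C\in\langle\M,e_C\rangle$. Property 1 follows from $W_Cv_\lambda=(v_\lambda\otimes v_\lambda)W_C$. Property 2 follows from
\[\langle\Phi(m)_Cx,y\rangle=(\tau\otimes\tau)\big((1\otimes m)\Delta(xy^*)\big)=\tau(m)\tau(xy^*)\qquad(x,y\in\M).\]

For property 3, put $\Delta_2=(\Delta\otimes\id)\Delta=(\id\otimes\Delta)\Delta$ and $\P=\Delta_2(\M_C)\subset(\M\oo\M)\oo\M$. The map $\Delta\otimes\id$ is $\|\cdot\|_2$-isometric and commutes with the projections $\Pi_X$ on the last leg, so $\P$ is thick. For cliques $D,D'$ set
\[X_{D,D'}=(\id\otimes\Delta)(\Omega_{C,D})\,(1\otimes\Omega_{D,D'}),\qquad Y_{D'}=(\Delta\otimes\id)(\Omega_{C,D'}).\]
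By \eqref{omega} we have $\sum_{D,D'}X_{D,D'}X_{D,D'}^*=\sum_{D'}Y_{D'}Y_{D'}^*=1$, and for $m\in\M_C$,
\[\Delta_2(m)X_{D,D'}=X_{D,D'}\,(\id\otimes\varphi_{D,D'})(\varphi_{C,D}(m)),\qquad\Delta_2(m)Y_{D'}=Y_{D'}\,(\Delta\otimes\id)(\varphi_{C,D'}(m)).\]
So $X_{D,D'}$ and $Y_{D'}$ lie in $\Y_{D'}(\P)$ by \eqref{criterion}. Lemma \ref{orth} now shows that $c_{D,D'}=Y_{D'}^*X_{D,D'}$ belongs to $\M\oo\M\oo\M_{D'}$, and that
\[X_{D,D'}=Y_{D'}c_{D,D'},\qquad\sum_Dc_{D,D'}c_{D,D'}^*=Y_{D'}^*Y_{D'}.\]
Right multiplication by $c_{D,D'}$ commutes with $1\otimes1\otimes b_{D'}$. Therefore, for $x,y\in\M$,
\begin{align*}
\langle\Phi(\Phi(b))_Cx,y\rangle&=\sum_{D,D'}\big\langle(1\otimes1\otimes b_{D'})(\Delta_2(x)X_{D,D'}),\Delta_2(y)X_{D,D'}\big\rangle\\
&=\sum_{D'}\big\langle(1\otimes1\otimes b_{D'})(\Delta_2(x)Y_{D'}),\Delta_2(y)Y_{D'}\big\rangle=\langle\Phi(b)_Cx,y\rangle.\qedhere
\end{align*}
\end{proof}

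Let $s$ be the support projection of $\Phi$. By equivariance, $s\in\M'\cap\N$. Since $\M_D'\cap\M=\mathbb C1$ for each clique $D$, the algebra $\M'\cap\N$ is the center of $\N$. So $s$ is central, $\Phi(b)=\Phi(bs)$ for all $b$, and $\Phi$ is faithful on $\N s$. Put
\[\Phi_0(b)=\Phi(b)s,\qquad\A=\Phi_0(\N)\subset\N s.\]
As $\Phi\circ\Phi_0=\Phi$, the map $\Phi_0$ restricts to a faithful unital idempotent on $\N s$. For $b\in\A$, the positive element $\Phi_0(b^*b)-b^*b$ is killed by $\Phi_0$, so it is zero. Thus $\A$ lies in the multiplicative domain of $\Phi_0$. It follows that $\A$ is a von Neumann subalgebra of $\N s$ and that $\Phi_0$ is a conditional expectation from $\N s$ onto $\A$. The group $\La$ acts on $\A$ by conjugation.

In the model case $\La=\Ga$ one finds $\A=\bigoplus_D\ell^\infty(\Ga/\Ga_D)$. The next lemma shows that $\A$ is always discrete.

\begin{lem}\label{atomic}
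$\A$ is a direct sum of finite dimensional matrix algebras.
\end{lem}

\begin{proof}
Let $z\in\A$ be a non-zero central projection. It suffices to find a non-zero finite dimensional normal representation of $\A z$. Take a normal state $\omega$ on $\A$ with $\omega(z)=1$. Write $\omega(\Phi_0(b))=\langle b\zeta,\zeta\rangle$ with $\zeta\in L^2(\N)$ positive, so that $z\zeta=\zeta$. Choose $x_i\in\A$ such that $(x_i\zeta)_i$ is an orthonormal basis of $\K=\overline{\A\zeta}$. By Proposition \ref{Phi}(2),
\[\langle v_\lambda x_i\zeta,x_j\zeta\rangle=\omega(x_j^*\Phi_0(v_\lambda)x_i)=\tau(v_\lambda)\,\omega(x_j^*x_i).\]
Hence the whole family $(v_\lambda x_i\zeta)_{\lambda,i}$ is orthonormal.

Choose a non-zero spectral projection $r=1_{[1/n,n]}(\zeta)$, a clique $D$ and $y\in\M$ such that $\kappa=rye_D\neq0$. Then $\kappa\in\N\cap L^2(\N)$ and $\zeta\kappa\neq0$. The vectors $(v_\lambda^*e_D)_{\lambda\in\La}$ form an orthonormal basis of $L^2(\N)e_D$, and
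\[\langle x_i\zeta\kappa,v_\lambda^*e_D\rangle=\Tr(\kappa v_\lambda x_i\zeta)=\langle v_\lambda x_i\zeta,\kappa^*\rangle.\]
Bessel's inequality gives
\[\sum_i\|x_i\zeta\kappa\|_{2,\Tr}^2=\sum_{i,\lambda}|\langle v_\lambda x_i\zeta,\kappa^*\rangle|^2\leq\|\kappa\|_{2,\Tr}^2<\infty.\]
So $J:\K\to L^2(\N)$, $J\xi=\xi\kappa$, is a non-zero Hilbert--Schmidt operator which intertwines the left actions of $\A$. An eigenspace of $J^*J$ for a non-zero eigenvalue gives the required representation.
\end{proof}

\section{Reconstruction of clique subgroups for arbitrary graphs}

We keep the notation of Section \ref{sec.exp}. We first extract subgroups of $\La$ from $\A$, and then enlarge them until their algebras are sums of corners of clique algebras.

\begin{prop}\label{subgroups}
For every clique $C$ there is a subgroup $\Sigma<\La$ such that $\M_C\prec\L(\Sigma)$ and such that $\L(\Sigma)\subset\M$ satisfies the hypotheses of Proposition \ref{position}.
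\end{prop}

\begin{proof}
Let $\xi=W_C(1)$. Since $\Phi(1-s)=0$, we have $(1\otimes s)\xi=\xi$. By Lemma \ref{atomic}, there is a minimal central projection $z$ of $\A$ with $(1\otimes z)\xi\neq0$. Put $\Sigma=\{\lambda\in\La:v_\lambda zv_\lambda^*=z\}$.

\emph{We have $\M_C\prec\L(\Sigma)$.} Otherwise there are $u_n\in\sU(\M_C)$ with $\sum_{\lambda\in\Sigma\mu}|\hat u_n(\lambda)|^2\to0$ for every $\mu\in\La$. Let $z'$ be a minimal central projection of $\A$, and let $\xi'\in z'\HH$ and $\nu\in\La$. Then $zv_\lambda\xi'=0$ unless $v_\lambda z'v_\lambda^*=z$, and the elements $\lambda$ with the latter property lie in a single coset $\Sigma\mu$. Thus
\[\|(1\otimes z)\Delta(u_n)(v_\nu\otimes\xi')\|^2=\sum_\lambda|\hat u_n(\lambda)|^2\,\|zv_\lambda\xi'\|^2\to0.\]
For $\xi'\in(1-s)\HH$ this expression is zero. So $(1\otimes z)\Delta(u_n)\to0$ strongly on $L^2(\M)\otimes\HH$. However, $\Phi(z)_C$ commutes with right multiplication by $u_n$, whence
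\[\|(1\otimes z)\Delta(u_n)\xi\|^2=\langle\Phi(z)_Cu_n,u_n\rangle=\langle\Phi(z)_C1,1\rangle=\|(1\otimes z)\xi\|^2>0.\]
This is a contradiction.

\emph{Every corner of $\L(\Sigma)$ is intertwined into a clique algebra.} Let ${\rm tr}$ be the tracial state of the matrix algebra $\A z$. The normal state $b\mapsto{\rm tr}(\Phi_0(b)z)$ on $\N$ is $\Sigma$-invariant and restricts to $\tau$ on $\M$. So its density $d\in L^1(\N)$ commutes with $\L(\Sigma)$. If $q\in\L(\Sigma)'\cap\M$ is a non-zero projection, then $qdq$ commutes with $\L(\Sigma)q$, and $\Tr(qdq)=\tau(q)>0$. By Theorem \ref{popa}(4), $\L(\Sigma)q\prec\M_D$ for some clique $D$.

\emph{The algebra $\L(\Sigma)$ is thick.} Enumerate the sets $\gamma\Ga_R\gamma'$, with $\gamma,\gamma'\in\Ga$ and $R$ small, as $X_1,X_2,\dots$, and put $f(\lambda)=\sum_j2^{-j}\|\Pi_{X_j}(v_\lambda)\|_2^2$. By Lemma \ref{thick} there are $u_n\in\sU(\M_C)$ such that $(\Delta(u_n))$ escapes. Then
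\[\sum_\lambda|\hat u_n(\lambda)|^2f(\lambda)=\sum_j2^{-j}\|\Pi_{X_j}(\Delta(u_n))\|_2^2\to0.\]
By (I4), there are a finite set $F\subset\La$ and $\lambda_n\in F\Sigma F$ with $f(\lambda_n)\to0$. Along a subsequence we have $\lambda_n=\mu\sigma_n\nu$ with $\mu,\nu$ fixed and $\sigma_n\in\Sigma$. Since $(v_{\lambda_n})$ escapes, so does $(v_{\sigma_n})$.
\end{proof}

\begin{thm}\label{blocks}
Let $\Ga$ be a graph product of icc property (T) groups over any graph, and assume that $\M=\L(\Ga)=\L(\La)$. For every clique $C$ there are a subgroup $\La_C<\La$ and partial isometries $\Omega_D\in\M$, indexed by the cliques, such that $\Omega_C\neq0$, $\Omega_D^*\Omega_D\in\M_D$, $\sum_D\Omega_D\Omega_D^*=1$ and
\[\L(\La_C)=\bigoplus_D\Omega_D\M_D\Omega_D^*.\]
\end{thm}

\begin{proof}
For each clique $C$, choose $\Sigma_C$ as in Proposition \ref{subgroups}. Let $(\Omega^C_D)_D$ be the partial isometries which Proposition \ref{position} associates with $\L(\Sigma_C)$.

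\begin{claim}\label{symmetry}
$\Omega^C_D\neq0$ if and only if $\M_D\prec\L(\Sigma_C)$. In particular, $\Omega^C_C\neq0$.
\end{claim}

\noindent\emph{Proof of Claim \ref{symmetry}.}
Suppose that $X$ implements $\M_D\prec\L(\Sigma_C)$ as in Theorem \ref{popa}(1). For some $D'$ the row $X(1_k\otimes\Omega^C_{D'})$ is non-zero, and it implements $\M_D\prec\M_{D'}$. By Lemma \ref{groups}(4) we get $D'=D$, so $\Omega^C_D\neq0$.

Conversely, suppose that $\Omega^C_D\neq0$. Then $\L(\Sigma_C)\prec\M_D\prec\L(\Sigma_D)$, and (I3) gives $\L(\Sigma_C)\prec\L(\Sigma_D)$. By (I5) we have $\M_C\prec\L(\Sigma_D)$, so $\Omega^D_C\neq0$ by the first paragraph. The same argument with $C$ and $D$ exchanged now yields $\M_D\prec\L(\Sigma_C)$.\hfill$\blacksquare$

\medskip
Fix $C$ and write $\Sigma=\Sigma_C$, $\Omega_D=\Omega^C_D$ and $z_D=\Omega_D\Omega_D^*$. Put
\[\B=\bigoplus_D\Omega_D\M_D\Omega_D^*\supset\L(\Sigma),\qquad\La_C=\{\lambda\in\La:v_\lambda\in\B\}.\]
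We first show that
\begin{equation}\label{comm}
[\Sigma:\Sigma\cap\lambda\Sigma\lambda^{-1}]<\infty\quad\Longrightarrow\quad\lambda\in\La_C.
\end{equation}
For such $\lambda$, the set $\Sigma\lambda\Sigma$ is a finite disjoint union of cosets $\mu_i\Sigma$. If $u\in\sU(\L(\Sigma))$, then $uv_\lambda=\sum_iv_{\mu_i}c_i$ with contractions $c_i\in\L(\Sigma)$, and so $uv_\lambda\Omega_D=\sum_iv_{\mu_i}\Omega_D(\Omega_D^*c_i\Omega_D)$. By \eqref{criterion} we get $v_\lambda\Omega_D\in\Y_D(\L(\Sigma))=\Omega_D\M_D$. Hence $v_\lambda=\sum_Dv_\lambda\Omega_D\Omega_D^*\in\B$, which proves \eqref{comm}.

It remains to show that $\B z_D\subset\L(\La_C)$ whenever $z_D\neq0$. By Claim \ref{symmetry}, there is a non-zero $\M_D$-$\L(\Sigma)$-subbimodule $\K\subset L^2(\M)$ of finite right dimension. The factor $\M_D$ acts faithfully on $\K$. So $\Omega_D\K$ is a non-zero $\B$-$\L(\Sigma)$-subbimodule of finite right dimension. Since $\L(\Sigma)\subset\B$, it follows from (I5) and \eqref{comm} that $\Omega_D\K\subset\ell^2(\La_C)\subset L^2(\B)$.

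Being a closed left $\B$-submodule of $L^2(\B)$, the space $\Omega_D\K$ equals $L^2(\B)p$ for a non-zero projection $p\in\B z_D$. Thus $\B p\subset\L(\La_C)$, and therefore $\B p\B\subset\L(\La_C)$. As $\B z_D$ is a factor, $\B p\B$ spans a weakly dense subspace of it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Identify $\L(\Ga)$ with $\L(\La)$ via $\Theta$, and apply Theorem \ref{blocks}. The center of $\L(\La_C)$ is finite dimensional. So the union $K$ of the finite conjugacy classes of $\La_C$ is a finite normal subgroup, and $\La_C/K$ is icc. The projection $p=|K|^{-1}\sum_{k\in K}v_k$ is central in $\L(\La_C)$, and $\L(\La_C)p\cong\L(\La_C/K)$ is a factor. Hence $p=\Omega_D\Omega_D^*$ for some clique $D$. Since $\tau(p)=1/|K|$, we obtain
\[\L(\La_C/K)\cong\L(\Ga_D)^{1/|K|}.\]
Theorem \ref{products} forces $K=1$. So $\L(\La_C)$ is a factor, and since $\Omega_C\neq0$, the partial isometry $\Omega_C$ is a unitary. Applying Theorem \ref{products} to the isomorphism $\ad(\Omega_C):\L(\Ga_C)\to\L(\La_C)$ gives \eqref{local}.
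\end{proof}

\section{Assembling the clique subgroups}

In this section we prove Theorem \ref{B}. The vertex groups are arbitrary icc groups, and $\M=\L(\Ga)=\L(\La)$. For $a\in V$ put
\[\sX_a=\{x\in\sU(\M):xu_gx^*\in\mathbb T\La\text{ for all }g\in\Ga_a\}.\]
This set is invariant under left multiplication by $\mathbb T\La$ and under right multiplication by $\sU_{\lk(a)}$. Throughout the section we assume that
\begin{equation}\label{edges}
\sX_a\cap\sX_b\neq\emptyset\quad\text{whenever }b\in\st(a).
\end{equation}
This is the only part of the hypothesis \eqref{local} that we need.

\begin{lem}\label{cosets}
Let $x,y\in\sX_a$. Then $x\M_{\lk(a)}x^*=\L(\Sigma)$ for a subgroup $\Sigma<\La$, and $v_\lambda y\in x\sU_{\lk(a)}$ for some $\lambda\in\La$.
\end{lem}

\begin{proof}
Let $\Ga_a$ act on $L^2(\M)$ by $\pi(g)\xi=(xu_gx^*)\xi(yu_gy^*)^*$. The unitary $\xi\mapsto x^*\xi y$ carries $\pi$ to the conjugation representation on $\ell^2(\Ga)$. By Lemma \ref{groups}(1), the space of fixed vectors of $\pi$ is $xL^2(\M_{\lk(a)})y^*$, and it contains every finite dimensional subrepresentation.

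On the other hand, $\pi$ permutes the lines $\mathbb Cv_\lambda$. If $\lambda$ lies in the support of a fixed vector, then the line $\mathbb Cv_\lambda$ has a finite orbit, and so $v_\lambda\in x\M_{\lk(a)}y^*$. Thus $xL^2(\M_{\lk(a)})y^*$ is spanned by the unitaries $v_\lambda$ which it contains. This gives the second assertion, and taking $y=x$ gives the first.
\end{proof}

By a \emph{path from $F$ to $w$} we mean a path $a_0,\dots,a_m$ in $\sG$ with $a_0\in F$ and $a_m=w$.

\begin{lem}\label{paths}
Let $F\subset V$ be such that $u_g\in\mathbb T\La$ for all $g\in\Ga_F$. Let $w\in V$ and let $x\in\sX_w$ satisfy $\tau(x)\neq0$. Then for every path $a_0,\dots,a_m$ from $F$ to $w$,
\begin{equation}\label{pathproduct}
x\in\sU_{\lk(a_0)}\sU_{\lk(a_1)}\cdots\sU_{\lk(a_m)}.
\end{equation}
\end{lem}

\begin{proof}
Put $x_0=1\in\sX_{a_0}$. By \eqref{edges} and Lemma \ref{cosets}, we can successively choose
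\[x_{i+1}\in\sX_{a_i}\cap\sX_{a_{i+1}}\cap x_i\sU_{\lk(a_i)}\qquad(0\leq i<m),\]
and then $\lambda\in\La$ such that $x_{m+1}:=v_\lambda x\in x_m\sU_{\lk(a_m)}$. For $0\leq i\leq m$ write $x_i\M_{\lk(a_i)}x_i^*=\L(\Sigma_i)$. This algebra contains $x_{i+1}x_i^*$, so
\[v_\lambda x=(x_{m+1}x_m^*)\cdots(x_1x_0^*)\in\L(\Sigma_m)\cdots\L(\Sigma_0).\]
The coefficient of $v_\lambda x$ at $\lambda$ is $\tau(x)\neq0$. Hence $\lambda=\lambda_m\cdots\lambda_0$ with $\lambda_i\in\Sigma_i$, and
\[x=v_\lambda^*x_{m+1}=(x_0^*v_{\lambda_0}^*x_1)(x_1^*v_{\lambda_1}^*x_2)\cdots(x_m^*v_{\lambda_m}^*x_{m+1}).\]
The $i$-th factor equals $(x_i^*v_{\lambda_i}^*x_i)(x_i^*x_{i+1})$, which lies in $\sU_{\lk(a_i)}$.
\end{proof}

The following inductive step is the one place where the absence of two-pairs is used.

\begin{prop}\label{step}
Assume that $\sG$ has no two-pair. Let $\emptyset\neq F\subsetneq V$ be such that $u_g\in\mathbb T\La$ for all $g\in\Ga_F$. Then there are $w\in V\setminus F$ and $\theta\in\PC(\M)$ such that $\theta$ is the identity on $\M_F$ and $\theta(u_g)\in\mathbb T\La$ for all $g\in\Ga_w$.
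\end{prop}

\begin{proof}
For $b\in V$, let $R_b$ be the union of those connected components of $V\setminus\st(b)$ which meet $F$. Choose $w\in V\setminus F$ with $|R_w|$ minimal, and put
\[R=R_w,\qquad S=\partial R\cup(F\setminus R),\qquad T=\{b\in V\setminus F:R_b=R\}.\]
Then $w\in T$ and $F\subset R\cup S$. For $b\in T$, the set $R$ is a union of components of $V\setminus\st(b)$ and contains $F\setminus\lk(b)$. Hence
\begin{equation}\label{RST}
S\subset\lk(b)\quad\text{and}\quad R\cap\st(b)=\emptyset\qquad\text{for all }b\in T.
\end{equation}
In particular, $T$ is disjoint from $R\cup S$.

For $b\in F\cap R$ we have $\st(b)\subset R\cup S$. Let $A_b$ be the component of $V\setminus\st(b)$ which contains $w$. We check that
\begin{equation}\label{TinA}
T\subset A_b\quad\text{for all }b\in F\cap R.
\end{equation}
Any $c\in T\setminus\{w\}$ is joined to $w$ by a path avoiding $S$. This is clear if $c$ and $w$ are adjacent. Otherwise it holds because $S\subset\lk(c)\cap\lk(w)$ and $c,w$ is not a two-pair. Since $\partial R\subset S$, such a path cannot enter $R$. So it avoids $\st(b)$, proving \eqref{TinA}.

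Finally, put
\[L=\{b\in F\cap R:A_b\cap F=\emptyset\}.\]
By \eqref{RST} no edge joins $L$ to $T$, so $\Ga_{L\cup T}=\Ga_L\ast\Ga_T$.

\begin{claim}\label{c1}
There is $y\in\sX_w\cap\sU_{L\cup T}$ which satisfies \eqref{pathproduct} for every path from $F$ to $w$.
\end{claim}

\noindent\emph{Proof of Claim \ref{c1}.}
Let $b\notin L\cup T$. We first find a path $a_0,\dots,a_m$ from $F$ to $w$ such that $b\notin\lk(a_i)$ for all $i<m$.
\begin{itemize}
\item If $b\in F\setminus R$, then $b\in\lk(w)$, and we take the path $b,w$.
\item If $b\in F\cap R$, then $A_b$ meets $F$, and we take a path inside $A_b$.
\item If $b\notin F$, then $w\in R_b\cup\partial R_b$. Indeed, otherwise $R_b$ would miss $\st(w)$, which gives $R_b\subset R_w$, and minimality would force $b\in T$. So there is a path with $a_0,\dots,a_{m-1}\in R_b$.
\end{itemize}
Since $\sX_w$ is non-empty and invariant under left multiplication by $\La$, it contains some $x$ with $\tau(x)\neq0$. Applying Lemma \ref{paths} to the path just found gives $x\in\sU_{V\setminus\{b\}}\sU_{\lk(w)}$, and hence $x\M_wx^*\subset\M_{V\setminus\{b\}}$. As this holds for all $b\notin L\cup T$, we get $x\M_wx^*\subset\M_{L\cup T}$. By Lemma \ref{factor}(1), there is $y\in\sU_{L\cup T}\cap x\sU_{\lk(w)}$. Then $y\in\sX_w$, and $y$ inherits \eqref{pathproduct} from $x$, because the last factor there is $\sU_{\lk(w)}$.\hfill$\blacksquare$

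\begin{claim}\label{c2}
We have $y=y_Ly_T$ with $y_L\in\sU_L$ and $y_T\in\sU_T$.
\end{claim}

\noindent\emph{Proof of Claim \ref{c2}.}
Let $b\in L$. Since $b,w$ is not a two-pair, there is a path $b=a_0,\dots,a_m=w$ avoiding $\lk(b)\cap\lk(w)$. Take a shortest one, so that $b\notin\lk(a_i)$ for $i\geq2$. The vertex $a_1$ lies outside $\st(w)$ and is adjacent to $b\in R$, so $a_1\in R$. By \eqref{RST}, both $\lk(a_0)$ and $\lk(a_1)$ miss $T$. Hence \eqref{pathproduct} gives $y\in\sU_{V\setminus T}\sU_{V\setminus\{b\}}$.

Let $\gamma\in\Ga_L\ast\Ga_T$ lie in the support of $y$ with respect to $\Ga$. Then $\gamma\in\Ga_{V\setminus T}\Ga_{V\setminus\{b\}}$, and applying $r_{L\cup T}$ gives $\gamma\in\Ga_L\cdot(\Ga_{L\setminus\{b\}}\ast\Ga_T)$. So in the reduced form of $\gamma$, every $\Ga_L$-syllable which follows a $\Ga_T$-syllable lies in $\Ga_{L\setminus\{b\}}$. Since $b\in L$ was arbitrary, there is no such syllable. Thus $y$ is supported on $\Ga_L\Ga_T$, and Lemma \ref{factor}(2) applies.\hfill$\blacksquare$

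\medskip
Partition $L$ into classes $L_1,\dots,L_k$ according to the value of $A_b$, and write $A^i$ for the value on $L_i$. If $L=\emptyset$, take $k=0$ and $y_L=1$.

\begin{claim}\label{c3}
The algebras $\M_{L_1},\dots,\M_{L_k}$ commute with each other, and $y_L=y_1\cdots y_k$ with $y_i\in\sU_{L_i}$.
\end{claim}

\noindent\emph{Proof of Claim \ref{c3}.}
For $b\in L$ put $\bar A_b=A_b\cup\partial A_b$ and $L^b=L\cap\bar A_b=L\cap\partial A_b$. For $c\in L$ we have
\[c\notin L^b\iff A_b\cap\st(c)=\emptyset\iff A_b\subset A_c.\]
When these conditions hold, $L^b\subset L\cap\bar A_c\subset\partial A_c\subset\lk(c)$. So $L^b$ is a union of classes, and all its vertices are adjacent to all vertices of $L\setminus L^b$. If $A_b\not\subset A_c$, then $c\in L^b$ and $b\notin L^b$. Hence the sets $L^b$ separate any two classes, and $\M_L=\M_{L_1}\oo\cdots\oo\M_{L_k}$.

Let $c\in L^b$. There is a path $c=a_0,a_1,\dots,a_m=w$ with $a_1,\dots,a_m\in A_b$, and \eqref{pathproduct} gives $y\in\sU_{\lk(c)}\sU_{\bar A_b}$. Thus $y^*\M_cy\subset\M_{\bar A_b}$. Since $y_T\in\M_{\bar A_b}$ by \eqref{TinA}, we get
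\[y_L^*\M_cy_L\subset\M_{\bar A_b}\cap\M_L=\M_{L^b}.\]
By Lemma \ref{factor}(3), $y_L$ is an elementary tensor in $\M_{L^b}\oo\M_{L\setminus L^b}$, for every $b\in L$. By multiplicativity of the Schmidt rank, a non-zero tensor which is elementary for several bipartitions is elementary for their common refinement. Here that refinement is $L_1,\dots,L_k$. As $y_L$ is unitary, its factors can be rescaled to unitaries.\hfill$\blacksquare$

\medskip
We can now construct $\theta$. The unitary $y_T\in\M_{V\setminus R}$ commutes with $\M_S$ by \eqref{RST}. So the decomposition $V=(R\cup S)\cup(V\setminus R)$ gives a partial conjugation $\theta_0$ which is the identity on $\M_{R\cup S}$ and equals $\ad(y_T)$ on $\M_{V\setminus R}$.

For $1\leq i\leq k$, the unitary $y_i\in\M_{V\setminus A^i}$ commutes with $\M_{\partial A^i}$. Take the partial conjugation by $y_i^*$ for the decomposition $V=(A^i\cup\partial A^i)\cup(V\setminus A^i)$, and compose it with $\ad(y_i)$. This gives $\theta_i\in\PC(\M)$ which is the identity on $\M_{V\setminus A^i}$ and equals $\ad(y_i)$ on $\M_{A^i}$.

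All of $\theta_0,\dots,\theta_k$ fix $\M_F$ pointwise, and in particular they fix every $y_j$. By \eqref{TinA} and Claim \ref{c3}, the product $\theta_1\cdots\theta_k$ equals $\ad(y_L)$ on $\M_T$. Hence $\theta=\theta_1\cdots\theta_k\theta_0$ is the identity on $\M_F$ and equals $\ad(y)$ on $\M_w$. Since $y\in\sX_w$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Identify $\L(\Ga)$ with $\L(\La)$ via $\Theta$, so that \eqref{edges} holds. In the definition of a partial conjugation, every clique lies in $V_1$ or in $V_2$. Consequently, each element of $\PC(\M)$ agrees on each clique algebra with an inner automorphism of $\M$.

Let $\theta\in\PC(\M)$. The unitaries $\theta^{-1}(v_\lambda)$ give another identification of $\M$ with $\L(\La)$, for which \eqref{edges} still holds. Indeed, let $x\in\sX_a\cap\sX_b$ with $b\in\st(a)$, and write $\theta^{-1}=\ad(z)$ on $\M_{\{a,b\}}$. Then $\theta^{-1}(x)z$ conjugates $\Ga_{\{a,b\}}$ into $\theta^{-1}(\mathbb T\La)$.

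After an inner automorphism, one vertex group lies in $\mathbb T\La$. We then apply Proposition \ref{step} repeatedly, changing the identification as above after each step. This produces $\theta\in\PC(\M)$ with $\theta(u_g)\in\mathbb T\La$ for all $g\in\Ga$, relative to the original identification. Write $\theta(u_g)=\eta(g)v_{\delta(g)}$. Then $\eta$ and $\delta$ are homomorphisms. The map $\delta$ is injective because $\theta$ preserves the trace, and it is surjective because $\theta$ is. Thus $\Theta=\Psi_{\eta,\delta}\circ\theta^{-1}$.
\end{proof}

\section{Superrigidity results and their optimality}

We begin with the construction which shows that two-pairs obstruct superrigidity.

\begin{lem}\label{replace}
Let $a,b$ be a two-pair and put $S=\lk(a)\cap\lk(b)$. Let $K_a<\Ga_a$ and $K_b<\Ga_b$ be subgroups, and let $H$ be a group containing $K=K_a\ast K_b$. Assume that there are a trace preserving $\ast$-isomorphism $\psi:\L(K)\to\L(H)$ and unitaries $x,y\in\L(H)$ such that $\psi=\ad(x)$ on $\L(K_a)$ and $\psi=\ad(y)$ on $\L(K_b)$. Then
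\[\L(\Ga)\cong\L(\La),\qquad\text{where }\La=\Ga\ast_{\Ga_S\times K}(\Ga_S\times H).\]
\end{lem}

\begin{proof}
Let $A$ be the component of $a$ in $V\setminus S$, and put $V_1=A\cup S$ and $V_2=V\setminus A$. Then $b\in V_2$ and $\Ga=\Ga_{V_1}\ast_{\Ga_S}\Ga_{V_2}$. For $G\in\{K,H\}$ define
\[\La_1(G)=\Ga_{V_1}\ast_{\Ga_S\times K_a}(\Ga_S\times G),\qquad\La_2(G)=\La_1(G)\ast_{\Ga_S\times K_b}\Ga_{V_2}.\]
Comparing presentations shows that $\La_2(K)=\Ga$ and $\La_2(H)=\La$.

The isomorphism $\id\otimes(\ad(x^*)\circ\psi):\L(\Ga_S\times K)\to\L(\Ga_S\times H)$ fixes $\L(\Ga_S\times K_a)$ pointwise. Together with the identity of $\M_{V_1}$, it induces a trace preserving isomorphism $\psi_1:\L(\La_1(K))\to\L(\La_1(H))$. Now $\ad(y^*x)\circ\psi_1$ fixes $\L(\Ga_S\times K_b)$ pointwise. Together with the identity of $\M_{V_2}$, it induces an isomorphism $\L(\La_2(K))\to\L(\La_2(H))$.
\end{proof}

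\begin{proof}[Proof of Theorem \ref{C}]
Theorems \ref{A} and \ref{B} show that 1.\ implies 3., and 3.\ clearly implies 2.

Suppose that $a,b$ is a two-pair. Choose vertex groups in $\W$ such that $\Ga_a$ and $\Ga_b$ contain subgroups $K_a$ and $K_b$ of order two. For $\mathbb Z\leq A\leq\mathbb Q$, let $H_A=A\rtimes\mathbb Z/2\mathbb Z$, where the action is by inversion. Then $K=K_a\ast K_b=H_{\mathbb Z}$, and the generators of $K_a$ and $K_b$ are reflections, that is, they lie outside $A$. Put $H=H_{\mathbb Q}$.

Inversion acts essentially freely on the non-atomic space $\widehat A$. So there is a trace preserving isomorphism $\L(H_A)\cong M_2(\mathbb C)\otimes L^\infty[0,1]$, and we may fix a trace preserving isomorphism $\psi:\L(K)\to\L(H)$. If $Y\subset\widehat A$ is a fundamental domain, then every reflection $\rho$ anticommutes with the unitary $1_Y-1_{Y^{-1}}$. So the projections $(1\pm\rho)/2$ are equivalent, and both have center valued trace $1/2$. It follows that $\psi(\rho)$ is unitarily conjugate to $\rho$ in $\L(H)$, for every reflection $\rho\in K$.

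Lemma \ref{replace} now gives $\L(\Ga)\cong\L(\La)$ with $\La=\Ga\ast_{\Ga_S\times K}(\Ga_S\times H_{\mathbb Q})$. This group is the strictly increasing union of its subgroups $\Ga\ast_{\Ga_S\times K}(\Ga_S\times H_{(1/n!)\mathbb Z})$, so it is not finitely generated. The group $\Ga$ is finitely generated, since its vertex groups have property (T). Thus 2.\ fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
By \cite{Dy94,Ra94}, the hypothesis implies that all the factors $\L(\mathbb F_r)$, $1<r\leq\infty$, are isomorphic. Dykema and R\u adulescu \cite{DR01} proved that in this case $\Q_1\ast\Q_2\cong\Q_1\ast\Q_2\ast\L(\mathbb F_\infty)$ for all II$_1$ factors $\Q_1,\Q_2$. Let $a,b$ be a two-pair, let $0\neq A\leq\mathbb Q$, and put $H=\Ga_a\ast\Ga_b\ast A$. Since $\L(A)\cong\L(\mathbb Z)$ and $\mathbb F_\infty\ast\mathbb Z\cong\mathbb F_\infty$, there is an isomorphism
\[\psi:\M_a\ast\M_b\to\M_a\ast\M_b\ast\L(A)=\L(H).\]

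The factors $\M_a$ and $\M_b$ have property (T), and $\L(A)$ has the Haagerup property. So by \cite[Theorem 0.2]{IPP05}, the algebras $\psi(\M_a)$ and $\psi(\M_b)$ are unitarily conjugate to $\M_a$ and $\M_b$, in some order. The two resulting isomorphisms between these factors combine to an automorphism $\beta$ of $\M_a\ast\M_b$. Then $\psi\circ\beta^{-1}$ satisfies the hypothesis of Lemma \ref{replace} with $K_a=\Ga_a$ and $K_b=\Ga_b$.

The group $\La$ given by the lemma is the graph product obtained by adding to $\sG$ one vertex, with link $S$ and vertex group $A$. The abelianization of $\Ga$ is finite, so $A$ is the abelianization of $\La$ modulo torsion. Since $\mathbb Q$ has continuum many pairwise non-isomorphic subgroups, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{E}]
Let $a\in V$. Since $\st(a)\neq V$, the group $\Ga_{\lk(a)}$ has infinite index in both factors of $\Ga=\Ga_{V\setminus\{a\}}\ast_{\Ga_{\lk(a)}}\Ga_{\st(a)}$. The action on the Bass--Serre tree is therefore minimal and of general type. An amenable normal subgroup of $\Ga$ acts trivially on this tree, so it lies in $\Ga_{V\setminus\{a\}}$. As $a$ is arbitrary, the amenable radical of $\Ga$ is trivial. By \cite[Theorem 1.3]{BKKO14}, $C^*_r(\Ga)$ has a unique trace. Hence any $\ast$-isomorphism $C^*_r(\Ga)\to C^*_r(\La)$ preserves the canonical traces and extends to the von Neumann algebras, and Theorem \ref{C} applies.
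\end{proof}

\begin{rem}
The proof that 1.\ implies 3.\ in Theorem \ref{C} works for any icc property (T) vertex groups whose clique subgroups satisfy the conclusion of Theorem \ref{products}. We make no claim about amplifications of $\L(\Ga)$ or about infinite graphs.
\end{rem}

We end by returning to the graphs of \cite{CDD22,CDD23}. A graph belongs to ${\rm CC}_1$ if its cliques can be listed as $(C_i)_{i\in\mathbb Z/n\mathbb Z}$, with $n\geq4$, so that two distinct cliques meet exactly when they are consecutive and each clique has a vertex which lies in no other. Put $C_{i,i+1}=C_i\cap C_{i+1}$.

\begin{prop}\label{flowers}
A graph in ${\rm CC}_1$ with $n$ cliques has a two-pair if and only if $n=4$.
\end{prop}

\begin{proof}
The indices of the cliques containing a given vertex form an arc of one or two elements of $\mathbb Z/n\mathbb Z$. Distinct non-adjacent vertices $a,b$ have disjoint arcs. If $n\geq5$, these arcs are adjacent in at most one place, so $\lk(a)\cap\lk(b)$ is contained in a single set $C_{j,j+1}$. Removing a subset of $C_{j,j+1}$ leaves the graph connected. Hence $a,b$ is not a two-pair.

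If $n=4$, take $a\in C_{1,2}$ and $b\in C_{3,4}$. Then $S=\lk(a)\cap\lk(b)=C_{2,3}\cup C_{4,1}$. The disjoint sets $(C_1\cup C_2)\setminus S$ and $(C_3\cup C_4)\setminus S$ cover $V\setminus S$, and no edge joins them. So $a,b$ is a two-pair.
\end{proof}

\begin{rem}\label{four}
The statement of \cite[Theorem C]{CDD23} allows $n=4$. By Theorem \ref{D}, that case is incompatible with the isomorphism of the free group factors. The discrepancy can be traced to \cite[Theorem 5.2]{CDD22}, as quoted in \cite[Section 2.3]{CDD23}. It implies that if $x_{i,i+1}\in\sU_{C_{i,i+1}}\sU_{\lk(C_{i,i+1})}$ and $x_{1,2}\cdots x_{n,1}=1$, then each $x_{i,i+1}$ is a product of six unitaries from clique algebras.

For $n=4$ and $a,b$ as above, take $x_{1,2}=x_{3,4}=1$ and $x_{2,3}=x_{4,1}^*=u_g$, where $g\in\Ga_a\ast\Ga_b$ has at least seven syllables. Retracting onto $\Ga_a\ast\Ga_b$ shows that $u_g$ is not such a product. The results of \cite{CDD22,CDD23} used here, namely Theorems \ref{rigid} and \ref{products}, do not involve that statement.
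\end{rem}

\begin{thebibliography}{BKKO14}\footnotesize

\bibitem[AM10]{AM10} Y. Antol\'in, A. Minasyan, \textit{Tits alternatives for graph products}, J. Reine Angew. Math. \textbf{704} (2015), 55--83.

\bibitem[BV12]{BV12} M. Berbec, S. Vaes, \textit{W$^*$-superrigidity for group von Neumann algebras of left-right wreath products}, Proc. Lond. Math. Soc. \textbf{108} (2014), 1116--1152.

\bibitem[BCC24]{BCC24} M. Borst, M. Caspers, E. Chen, \textit{Rigid graph products}, arXiv:2408.06171.

\bibitem[BKKO14]{BKKO14} E. Breuillard, M. Kalantar, M. Kennedy, N. Ozawa, \textit{C$^*$-simplicity and the unique trace property for discrete groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{126} (2017), 35--71.

\bibitem[CF14]{CF14} M. Caspers, P. Fima, \textit{Graph products of operator algebras}, J. Noncommut. Geom. \textbf{11} (2017), 367--411.

\bibitem[CDD22]{CDD22} I. Chifan, M. Davis, D. Drimbe, \textit{Rigidity for von Neumann algebras of graph product groups I: Structure of automorphisms}, Anal. PDE \textbf{18} (2025), 1119--1146. Statements are cited from arXiv:2209.12996.

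\bibitem[CDD23]{CDD23} I. Chifan, M. Davis, D. Drimbe, \textit{Rigidity for von Neumann algebras of graph product groups II. Superrigidity results}, J. Inst. Math. Jussieu \textbf{24} (2025), 117--156. Statements are cited from arXiv:2304.05500.

\bibitem[CI17]{CI17} I. Chifan, A. Ioana, \textit{Amalgamated free product rigidity for group von Neumann algebras}, Adv. Math. \textbf{329} (2018), 819--850.

\bibitem[CIOS21]{CIOS21} I. Chifan, A. Ioana, D. Osin, B. Sun, \textit{Wreath-like products of groups and their von Neumann algebras I: W$^*$-superrigidity}, Ann. of Math. \textbf{198} (2023), 1261--1303.

\bibitem[Co76]{Co76} A. Connes, \textit{Classification of injective factors}, Ann. of Math. \textbf{104} (1976), 73--115.

\bibitem[DHI16]{DHI16} D. Drimbe, D. Hoff, A. Ioana, \textit{Prime II$_1$ factors arising from irreducible lattices in products of rank one simple Lie groups}, J. Reine Angew. Math. \textbf{757} (2019), 197--246.

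\bibitem[DV25]{DV25} D. Drimbe, S. Vaes, \textit{W$^*$-correlations of II$_1$ factors and embeddings of tensor products and graph products}, Preprint 2025.

\bibitem[Dy94]{Dy94} K. Dykema, \textit{Interpolated free group factors}, Pacific J. Math. \textbf{163} (1994), 123--135.

\bibitem[DR01]{DR01} K. Dykema, F. R\u adulescu, \textit{Rescalings of free products of II$_1$-factors}, Proc. Amer. Math. Soc. \textbf{131} (2003), 1813--1816.

\bibitem[GM19]{GM19} A. Genevois, A. Martin, \textit{Automorphisms of graph products of groups from a geometric perspective}, Proc. Lond. Math. Soc. \textbf{119} (2019), 1745--1779.

\bibitem[Gr90]{Gr90} E. Green, \textit{Graph products of groups}, PhD Thesis, University of Leeds, 1990.

\bibitem[HHM89]{HHM89} R. Hayward, C. Ho\`ang, F. Maffray, \textit{Optimizing weakly triangulated graphs}, Graphs Combin. \textbf{5} (1989), 339--349.

\bibitem[HI25]{HI25} C. Horbez, A. Ioana, \textit{Rigidity for graph product von Neumann algebras}, arXiv:2508.03662.

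\bibitem[Io11]{Io11} A. Ioana, \textit{Uniqueness of the group measure space decomposition for Popa's $\mathcal{HT}$ factors}, Geom. Funct. Anal. \textbf{22} (2012), 699--732.

\bibitem[IPP05]{IPP05} A. Ioana, J. Peterson, S. Popa, \textit{Amalgamated free products of weakly rigid factors and calculation of their symmetry groups}, Acta Math. \textbf{200} (2008), 85--153.

\bibitem[IPV10]{IPV10} A. Ioana, S. Popa, S. Vaes, \textit{A class of superrigid group von Neumann algebras}, Ann. of Math. \textbf{178} (2013), 231--286.

\bibitem[MvN43]{MvN43} F. J. Murray, J. von Neumann, \textit{On rings of operators IV}, Ann. of Math. \textbf{44} (1943), 716--808.

\bibitem[OAI26]{OAI26} OpenAI, \textit{An isomorphism of the free group factors}, Preprint, September 2026, \url{github.com/openai/math}.

\bibitem[Po03]{Po03} S. Popa, \textit{Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups I}, Invent. Math. \textbf{165} (2006), 369--408.

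\bibitem[Po06]{Po06} S. Popa, \textit{Deformation and rigidity for group actions and von Neumann algebras}, International Congress of Mathematicians, Vol. I, 445--477, Eur. Math. Soc., Z\"urich, 2007.

\bibitem[PV09]{PV09} S. Popa, S. Vaes, \textit{Group measure space decomposition of II$_1$ factors and W$^*$-superrigidity}, Invent. Math. \textbf{182} (2010), 371--417.

\bibitem[Ra94]{Ra94} F. R\u adulescu, \textit{Random matrices, amalgamated free products and subfactors of the von Neumann algebra of a free group, of noninteger index}, Invent. Math. \textbf{115} (1994), 347--389.

\bibitem[Va08]{Va08} S. Vaes, \textit{Explicit computations of all finite index bimodules for a family of II$_1$ factors}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{41} (2008), 743--788.

\end{thebibliography}
\end{document}
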